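\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1 (#2).}}

\title{The singular strata of harmonic maps\\ are no better than rectifiable}
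\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Naber and Valtorta proved that the $k$-th singular stratum of a stationary harmonic map is covered, up to a null set, by countably many $C^1$ submanifolds. We show that $C^1$ cannot be improved. Given any modulus of continuity $\omega$ and $1\le k\le m-3$, we construct a stationary harmonic map from the Euclidean $m$-ball to a smooth closed manifold whose singular set is a $k$-dimensional $C^1$ submanifold that meets every $k$-dimensional $C^{1,\omega}$ submanifold in a null set. For every finite $K$ and every $\alpha\in(0,1)$ we also construct, in large codimension, an energy minimizing map into a manifold with a $C^K$ metric which has the same property for $C^{1,\alpha}$ submanifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

This article asks whether the singular set of a harmonic map has any regularity beyond rectifiability. By a theorem of Naber and Valtorta \cite{NV}, the stratum $\cS^k(u)$ of a stationary harmonic map into a closed manifold can be covered, up to an $\mathcal H^k$-null set, by countably many $k$-dimensional $C^1$ submanifolds. Vedovato \cite{V} proved the corresponding result for minimizers of the $p$-energy. Since the maps solve an elliptic system, one may hope that these submanifolds can be taken of class $C^{1,\alpha}$, or even smooth. We give two negative answers.
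\begin{enumerate}
\item For stationary maps and smooth targets, no improvement at all is possible. For every modulus of continuity $\omega$, the singular set can be a $k$-dimensional $C^1$ submanifold with
\begin{equation}\label{eq:NR}
\mathcal H^k(\cS(u)\cap M)=0\quad\text{for every $k$-dimensional $C^{1,\omega}$ submanifold $M$.}\tag{NR}
\end{equation}
This happens in every codimension $d\ge3$, so already for a curve in $\R^4$. No energy concentrates, and all tangent maps at singular points are of the form $x/|x|$.
\item For energy minimizing maps, no H\"older improvement follows from finitely many derivatives of the target metric. For every $K$ and $\alpha$, and all large codimensions, there is a minimizer into a target with a $C^K$ metric for which \eqref{eq:NR} holds with $\omega(t)=t^\alpha$.
\end{enumerate}
The precise statements are Theorems \ref{thm:A} and \ref{thm:B}. They should be compared with the following results, where $m$ is the dimension of the domain.
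\begin{itemize}
\item \emph{Dimension.} Schoen and Uhlenbeck (1982, \cite{SU}) bounded the dimension of the singular set of a minimizer by $m-3$. Hardt and Lin (1987, \cite{HL87}) obtained $m-\lfloor p\rfloor-1$ for the $p$-energy.
\item \emph{Rectifiability.} Simon (1995, \cite{S95}) proved it for minimizers into analytic targets. Building on the quantitative stratification of Cheeger and Naber (2013, \cite{CN}), Naber and Valtorta (2017) treated smooth targets and all strata of stationary maps.
\item \emph{Further regularity in special cases.} For minimizers from $B^4$ to $\Sp^2$, the singular set consists of points and H\"older curves (Hardt and Lin, 1990, \cite{HL90}). Halavati and Spolaor (2026, \cite{HS}) show that, for analytic targets, a cylindrical stratum is analytic if the excess decays at a power rate.
\item \emph{Higher order rectifiability for varifolds.} The support of a stationary integral varifold is $C^2$-rectifiable (Menne, 2013, \cite{M}), and in fact $C^\infty$-rectifiable (Brena, De Lellis and Franceschini, 2025, \cite{BDF}).
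\item \emph{Examples.} For smooth targets, tangent maps need not be unique (White, 1992, \cite{W}; Hirsch, 2025, \cite{H}). Fractal singular sets were constructed by Simon (2023, \cite{S23}) for stable minimal hypersurfaces, and by Jiang, Li and Yu (2026, \cite{JLY}) for stationary harmonic maps. In these examples the singular set lies in a point or a plane, so they say nothing about higher order rectifiability.
\end{itemize}
We do not settle the case of minimizers into $C^\infty$ targets, and we only treat $p=2$.

\subsection{Definitions and notation}

A weakly harmonic map $u\in W^{1,2}(B,\cN)$ into $(\cN,g)$ is \textbf{stationary} if its stress tensor $u^*g-\frac12\tr(u^*g)I$ is divergence free in the sense of distributions. Its \textbf{singular set} $\cS(u)$ is the set of its points of discontinuity. A \textbf{tangent map} at $p$ is an $L^2_{loc}$ limit of maps $u(p+r_i\,\cdot)$ with $r_i\to0$. The \textbf{stratum} $\cS^k(u)$ consists of the points at which no tangent map is invariant along a $(k+1)$-plane.

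A \textbf{modulus of continuity} is a positive nondecreasing function $\omega$ on $(0,\infty)$ with $\omega(0+)=0$. A $C^1$ submanifold $M$ is of class $C^{1,\omega}$ if locally $|T_aM-T_bM|\le C\omega(C|a-b|)$ for some $C$.

\paragraph{The domain and the target.} It will suffice to treat $k=1$. Fix $d\ge3$ and set
\begin{gather*}
\Omega=\{X\in\R^{d+1}: X_1^2+\dots+X_d^2<1\},\\
\cU=\Omega\times\Sp^{d-1}\times(-1,2)\times(-1,2)\times\{\xi\in\mathbb C:|\xi|<\tfrac1{2d}\}.
\end{gather*}
Points of $\cU$ are written $Y=(X,n,z,c,\xi)$. Norms of tensors on $\cU$ refer to the product metric $g_\flat$. \emph{The $X$-component of every map into $\cU$ will be the identity.} We put $\sigma=\frac2{d-1}g_{\Sp^{d-1}}$, and we fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$.

The group $O(d-1)$ acts on $(X_2,\dots,X_d)$ and on $(n_2,\dots,n_d)$. All our maps will be equivariant and all tensors invariant.

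\subsection{Basic tools and references: an overview}

The singular set will be a Weierstrass-type curve. We add one oscillation at a time, and change the target metric slightly at each step so that the map stays harmonic.

\paragraph{The clock.} The component $n$ is the direction from the singular curve. The component $z$ is a slowly increasing function of $t=-\log(\text{distance})$. It allows the target metric to act differently at different scales. Slow motions driven by flat warping functions come from White's example \cite{W}.

\paragraph{The oscillating field.} A smooth metric cannot by itself force an oscillation of wavelength $\ell$ and slope larger than a power of $\ell$. We therefore let the map create the oscillation. The component $c$ switches on a potential $-\mu_0|\xi|^2/\mathrm{dist}^2$. If $\mu_0$ exceeds the Hardy constant, there is a bound state $\xi=\psi\,e^{iy/\ell}$, where $y$ is arclength along the curve, and its amplitude is independent of $\ell$. Below the Hardy constant, which is the regime of minimizers, a polynomially small oscillation is amplified instead. This is Section \ref{sec:carrier}.

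\paragraph{Bending the curve.} The phase $y/\ell$ is now available on the target as $\arg\xi$. We use it to bend the curve with a metric perturbation whose size is essentially independent of $\ell$. The difficulty is that the stress tensor must remain exactly divergence free. This is Section \ref{sec:bend}.

\paragraph{Correcting the metric.} The tension is linear in the target metric, so errors can be removed one at a time. For errors that are smooth on the domain this device is used in \cite{JLY}, and Lemma \ref{lem:away} is a variant of their correction theorem. Our main errors are singular along the curve. Finally, the use of Hardy's inequality to prove minimality in high dimension goes back to J\"ager and Kaul \cite{JK}; see also \cite{H}.

\section{Preliminaries}

\subsection{The tension as a linear function of the metric}

Let $u$ be a smooth map from a Euclidean domain to a manifold, and let $g$ be any symmetric $2$-tensor on that manifold. The formula
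\begin{equation}\label{eq:tension}
\tau_g(u)(V)=\dv\big(g(\nabla u,V)\big)-\tfrac12\sum_a(L_Vg)(\partial_au,\partial_au)
\end{equation}
defines a field of covectors along $u$, linear in $g$. If $g$ is a metric, $\tau_g(u)=0$ is the harmonic map equation. Three properties follow directly from \eqref{eq:tension}.
\begin{enumerate}[(T1)]
\item $\tau_{\pi^*\gamma}(u)=\pi^*\tau_\gamma(\pi\circ u)$ for every smooth map $\pi$.
\item If $\varphi\circ u\equiv0$, then $\tau_{\varphi g}(u)=-\frac12\tr(u^*g)\,d\varphi$.
\item $u^*\tau_g(u)=\dv T$, where $T=u^*g-\frac12\tr(u^*g)I$ is the \emph{stress} of $u^*g$. In dimension $d+1$ one recovers $u^*g=T-\frac{\tr T}{d-1}I$.
\end{enumerate}

\begin{lemma}[Normal errors]\label{lem:normal}
Let $U:\cM\to\cU$ be a smooth map. Let $\pi$ be a smooth left inverse of $U$, defined on an open subset of $\cU$, such that $Y$ and $U(\pi Y)$ have the same $n$-component. Let $u=U\circ\iota$, and assume $\tr(u^*\sigma)=e\circ\iota$ with $e>0$. Let $E$ be a field of covectors along $U$. If $\tau_\gamma(\iota)=-U^*E$, then $\tau_H(u)=-E$ for
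\[
H=\pi^*\gamma+\varphi\sigma,\qquad \varphi(Y)=\frac{2}{e(\pi Y)}\big\langle E(\pi Y),\,Y-U(\pi Y)\big\rangle .
\]
If $\pi$ does not depend on $\xi$, the $\xi$-components of $u$ and $U\circ\iota$ need only agree on the support of the $\xi$-component of $E$.
\end{lemma}

\begin{proof}
Along $u$ we have $\varphi=0$ and $d\varphi=\frac2e(E-\pi^*U^*E)$. Apply (T1) and (T2).
\end{proof}

\begin{lemma}[Errors away from the singular set]\label{lem:away}
Let $u=(X,w(X))$, and let $E$ be a smooth field of covectors along $u$, supported at positive distance from the set where $u$ is not smooth. Then $\tau_{H_0+H_2}(u)=-E$ for tensors $H_0,H_2$ with
\[
\|H_0\|_{C^K}+\|H_2\|_{C^K}\le C\|E\|_{C^{K+1}}\big(1+\|w\|_{C^{K+2}(\supp E)}\big).
\]
Here $H_2=0$ for $X\notin\supp E$, and $H_0$ is a tensor on the factor $\Omega$ whose stress is divergence free outside $\supp E$.
\end{lemma}

\begin{proof}
Regard $n$ as a vector of $\R^d$, and write $Y=(X,w)$ and $E=(E_X,E_w)$. Take
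\[
H_2=\tfrac2{d+1}\langle E_w(X),w-w(X)\rangle\,|dX|^2 .
\]
By (T2), $E+\tau_{H_2}(u)=f\cdot dX$ with $f=E_X+E_w\cdot\nabla w$. Define a symmetric tensor by
\[
T_{1,d+1}=-\int_0^{X_1}f_{d+1},\qquad T_{11}=-\int_0^{X_1}(f_1+\partial_{d+1}T_{1,d+1}),\qquad T_{ii}=-\int_0^{X_i}f_i
\]
for $2\le i\le d$, the other entries being zero. Then $\dv T=-f$. Let $H_0$ be the tensor with stress $T$, and apply (T1) and (T3). If $u$ and $E$ are equivariant, we average $H_0$ over $O(d-1)$.
\end{proof}

\subsection{The divergence equation in a tube}

A curve $\Gamma=\{h(X_{d+1})e_1+X_{d+1}e_{d+1}\}$ is \textbf{admissible} if $h$ is smooth with bounded derivatives and $|h|+|h'|\le\mathrm{const}<\frac1{10}$. Given a parametrization $\Gamma(y)$, with unit normal $N(y)$ in the plane of $\Gamma$, the Fermi coordinates $(x,y)\in\R^d\times\R$ are defined by
\[
X=\Gamma(y)+x_1N(y)+\sum_{i=2}^dx_ie_i .
\]
The Euclidean metric is $|dx|^2+J^2dy^2$, where $J$ is an affine function of $x_1$ with coefficients depending on $y$. Unless otherwise stated $y$ is arclength, so that $J=1$ on $\Gamma$. We write
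\[
s=|x|,\qquad \nu=x/s,\qquad t=-\log s,\qquad \cL=\partial_t^2-(d-2)\partial_t .
\]
A function is in $\cO(As^a)$ if it, and each of its derivatives in $(t,\nu,y)$, is bounded by a constant times $As^a$. For a function $f(t,y)$ in $\cO(1)$ we have $s^2\Delta f=\cL f+\cO(s)$.

Let the index $0$ refer to the unit vector $J^{-1}\partial_y$, and let $i,j$ run over $1,\dots,d$. For a symmetric tensor $T$,
\begin{align}
J(\dv T)(\partial_y)&=\partial_i(J^2T_{i0})+J\partial_yT_{00},\label{eq:divy}\\
J(\dv T)(\partial_i)&=\partial_j(JT_{ij})+\partial_yT_{i0}-T_{00}\partial_iJ.\label{eq:divx}
\end{align}
We shall solve these equations slice by slice. Solution operators with control of supports are well known (see for instance \cite{IO}). We need a version adapted to a point singularity.

\begin{lemma}[Divergence on a slice]\label{lem:slice}
Let $0<\delta<1$. On $\{0<s<s_0\}\subset\R^d$ there are linear solution operators, commuting with $O(d)$, for the following problems.
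\begin{enumerate}[(i)]
\item $\dv V=f$, where $f\in\cO(s^{\delta-2})$ is scalar and $V\in\cO(s^{\delta-1})$.
\item $\dv S=f$, where $f\in\cO(s^{\delta-3})$ is a vector field and $S\in\cO(s^{\delta-2})$ is symmetric and trace free.
\end{enumerate}
Suppose $f$ is supported in $\{s\le s_1\}$. Then so is the solution, provided that $\int f=0$ in (i), and that $f$ is orthogonal to all conformal Killing fields of $\R^d$ in (ii).
\end{lemma}

\begin{proof}
Let $\nabla_S,\dv_S,\Delta_S$ denote the operators of the unit sphere. In (i), let $\bar f$ be the spherical mean of $f$ and take
\[
V=s^{1-d}\Big(\int_0^s\varrho^{d-1}\bar f(\varrho)\,d\varrho\Big)\nu+s\nabla_S\Delta_S^{-1}(f-\bar f).
\]
In (ii), take $S=p\big(\nu\otimes\nu-\frac{I-\nu\otimes\nu}{d-1}\big)+\nu\otimes V+V\otimes\nu+Z$, where $V$ and $Z$ are tangential and $Z$ is trace free. The radial and tangential parts of $\dv S$ are
\[
\partial_sp+\frac1s(d\cdot p+\dv_SV),\qquad \partial_sV+\frac1s\Big(d\cdot V-\frac{\nabla_Sp}{d-1}+\dv_SZ\Big).
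\]
Let $\mathcal K$ be the space of conformal Killing fields of the sphere. It consists of sums of rotations and gradients of first harmonics. On trace free symmetric tensors, $\dv_S$ has a natural right inverse defined on $\mathcal K^\perp$, because its composition with its adjoint is elliptic with kernel $\mathcal K$.

Split $f\cdot\nu=f_0+f_1+f_{\ge2}$ by the degree of the harmonics. Let $\nabla_Sg_1+f_{\rm rot}$ be the projection on $\mathcal K$ of the tangential part of $f$. Take $p=p_0+p_1$ and $V=\nabla_SV_1+V_{\rm rot}+s\nabla_S\Delta_S^{-1}f_{\ge2}$, where
\begin{gather*}
(s^dp_0)'=s^df_0,\qquad (s^dV_{\rm rot})'=s^df_{\rm rot},\\
\big(s^{d\mp1}(p_1\pm(d-1)V_1)\big)'=s^{d\mp1}(f_1\pm(d-1)g_1)
\end{gather*}
are integrated from $s=0$. This solves the radial equation and the $\mathcal K$-part of the tangential one. The remaining part is solved by $Z$, on each sphere separately. The estimates are immediate. The total integrals of the four right hand sides are the pairings of $f$ with the dilation, the rotations, the translations and the special conformal fields. This gives the claim on supports.
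\end{proof}

\section{Configurations}

We treat two cases at the same time.
\begin{itemize}
\item[(S)] $d\ge3$ and $\omega$ are arbitrary, $\lambda=\frac1{10}$ and $\mu_0=d^2$.
\item[(M)] $K\ge2$ and $\alpha\in(0,1)$ are given, and $\omega(t)=t^\alpha$. We set $\lambda=\alpha/10$ and $\Lambda=(2K+6)/\lambda$, take $d\ge2\Lambda+3$, and set $\mu_0=\Lambda(d-2-\Lambda)$.
\end{itemize}
The reference metric on $\cU$ is
\[
g_*=g_\flat-\tfrac12\mu(c)|\xi|^2\sigma,\qquad \mu(c)=\mu_0\,\chi(2c-\tfrac12).
\]

A \textbf{clock} is a solution $z(t)$, $t\ge t_0$, of $\dot z=v(z)$. Here $v\ge0$ is smooth, positive on $[z(t_0),z_\infty)$ and zero on $[z_\infty,\infty)$, for some $z_\infty<1$. On this range we use $t$ in place of $z$ as a coordinate on $\cU$. A tensor on $\cU$ is in $\cO(e^{-\delta t})$ if its components and all their derivatives in the coordinates $(t,X,n,c,\xi)$ are bounded by multiples of $e^{-\delta t}$. Covectors along a map are written in the same coordinates. We regard $\cL z=vv'-(d-2)v$ as a function of $z$, and likewise $\cL f$ for every function $f(z)$.

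\begin{lemma}[Flatness]\label{lem:flat}
A tensor in $\cO(Ae^{-\delta t})$, extended by zero for $z\ge z_\infty$, is smooth. If $|v'|\le\delta/(K+2)$, its $C^K$ norm is at most $CA$. The constant $C$ depends only on $t_0$, $v(z(t_0))$, $\|v\|_{C^K}$ and finitely many of the implied constants.
\end{lemma}

\begin{proof}
Since $\partial_z=v^{-1}\partial_t$ and $dt=dz/v$, the derivatives of order $k$ are bounded by $CAe^{-\delta t}v^{-k-2}$. Moreover $\frac d{dt}\log v(z(t))=v'(z(t))$, and this tends to zero as $t\to\infty$.
\end{proof}

\begin{definition}[Configuration]\label{def:conf}
A configuration $(\Gamma,u,g)$ consists of an admissible curve, a smooth map $u:\Omega\setminus\Gamma\to\cU$, and a smooth metric on $\cU$ with bounded derivatives, such that $\tau_g(u)=0$. We require that $z,c\in[0,1]$ and $|\xi|\le\frac1{4d}$ along $u$, and that the derivatives of $u$ are bounded away from $\Gamma$. We also require that there exist $s_0=e^{-t_0}$, $\delta>0$ and a clock such that:
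\begin{enumerate}[(i)]
\item in the tube $\{s<s_0\}$ we have $u=(X,\nu,z(t),0,\xi)$, with $\xi-\xi_0(y)\in\cO(s)$ for some $\xi_0\in\cO(1)$ of constant modulus;
\item for $X$ in this tube and $z\ge z(t_0)$,
\[
g=g_*+P(z)\sigma+H_0+H_1,\qquad P'=\cL z .
\]
Here $H_0$ is a tensor on $\Omega$ whose stress is divergence free in the tube, while $H_1\in\cO(e^{-\delta t})$ vanishes for $z\ge z_\infty$.
\end{enumerate}
\end{definition}

\begin{lemma}[Stationarity]\label{lem:stat}
The map of a configuration is weakly harmonic and stationary in $\Omega$.
\end{lemma}

\begin{proof}
We have $|\nabla u|\le C/s$, and $\Gamma$ has zero capacity. So $u\in W^{1,2}_{loc}$ is weakly harmonic. By (i) and (ii), its stress satisfies $T\nu=s^{-2}(\theta_0(t)\nu+O(s^\delta))$ for a bounded function $\theta_0$. Since $\nu$ has zero mean on spheres, the flux of $T$ through $\{s=\text{const}\}$ against a Lipschitz vector field is $O(s^{d-3+\delta})$, which tends to zero.
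\end{proof}

\begin{lemma}[Errors near the curve]\label{lem:near}
Let $u=(X,\nu,z(t),c,\xi)$ in a tube $\{s<s_0\}$, where $c\in\cO(1)$, $0<\delta<1$ and $|v'|\le\delta/(2K+4)$. Let $E$ be a field of covectors along $u$ which vanishes for $t<t_1$, with $t_1$ large and $s^2E\in\cO(s^\delta)$. Assume that, on the support of the $\xi$-component of $E$, $\xi$ agrees with a function $\hat\xi\in\cO(1)$.

Then $\tau_H(u)=-E$ on $\Omega\setminus\Gamma$ for a tensor $H=H_0+H_1+H_2$ with
\[
\|H\|_{C^K}\le Ce^{-\delta t_1/2},\qquad H_1\in\cO(e^{-\delta t/2}),
\]
where the constants do not depend on $t_1$. The tensors $H_0,H_2$ come from Lemma \ref{lem:away}, for an error supported in $\{s_0/4\le s\le s_0/2\}$. The tensor $H_1$ vanishes for $z\ge z_\infty$. It is independent of $\xi$ on any interval of $z$ on which $E$ has no $\xi$-component.
\end{lemma}

\begin{proof}
Let $\cM$ be the punctured tube, $\iota$ the identity, and $U=(X,\nu,z,c,\hat\xi)$. Let $\pi(Y)$ be the point with coordinates $t=t(z)$, $\nu=n$, $y=y(X)$. Put $A=e^{-\delta t_1/2}$ and $f=U^*E$. Then
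\[
f(\partial_y)\in\cO(As^{\delta/2-2}),\qquad f(\partial_i)\in\cO(As^{\delta/2-3}).
\]
We solve $\dv T=-f$ with $T_{00}=0$. First solve \eqref{eq:divy} for $J^2T_{i0}$ by Lemma \ref{lem:slice}(i). Then solve \eqref{eq:divx} for $JT_{ij}$ by Lemma \ref{lem:slice}(ii).

The tensor $T$ is trace free, so it is its own stress. It has no $dy^2$ term, so its components in the basis $dt,d\nu,dy$ are in $\cO(As^{\delta/2})$. Cut $T$ off between $s_0/4$ and $s_0/2$, call the result $\gamma$, and form $\pi^*\gamma+\varphi\sigma$ as in Lemma \ref{lem:normal}. Let $H_1$ be this tensor times a cutoff in $X$ which is supported in the tube and equals $1$ for $s\le3s_0/4$. Lemma \ref{lem:flat} bounds its norm. The remaining error is smooth, of size $O(A)$, and supported in $\{s_0/4\le s\le s_0/2\}$. Lemma \ref{lem:away} removes it.
\end{proof}

\subsection{The results: precise statements}

Let $\cN=\Sp^{d-1}\times\mathbb T^{d+5}$.

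\begin{theorem}[Stationary maps]\label{thm:A}
Let $d\ge3$ and $k\ge1$, and let $\omega$ be a modulus of continuity. There exist a smooth metric $g$ on $\cN$ and a stationary harmonic map $u:B^{d+k}\to(\cN,g)$ with the following properties.
\begin{enumerate}[(i)]
\item $\cS(u)=\cS^k(u)$ is a nonempty $k$-dimensional $C^1$ submanifold. Outside it $u$ is smooth, and $|\nabla u|\le C/\dist(\cdot,\cS(u))$.
\item Up to a rotation of the domain, every tangent map at a singular point is $(x,y)\mapsto(x/|x|,\mathrm{const})$, where $(x,y)\in\R^d\times\R^k$.
\item $\mathcal H^k(\cS(u)\cap M)=0$ for every $k$-dimensional $C^{1,\omega}$ submanifold $M$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Minimizing maps]\label{thm:B}
For every integer $K\ge2$ and every $\alpha\in(0,1)$ there is $d_0$ such that the following holds for $d\ge d_0$ and $k\ge1$. There exist a $C^K$ metric $g$ on $\cN$ and a map $u:B^{d+k}\to(\cN,g)$, which is the unique energy minimizer for its boundary values, and which satisfies (i)--(iii) with $\omega(t)=t^\alpha$.
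\end{theorem}

Both theorems are obtained by iterating the next proposition. For the graph $\Gamma$ of a $C^1$ function $h$, let $\nu_\Gamma(X)$ be the unit vector in the direction of
\[
\big((X_1-h)(1+h'^2)^{-1/2},X_2,\dots,X_d\big),
\]
where $h$ and $h'$ are evaluated at $X_{d+1}$.

\begin{proposition}[Inductive step]\label{prop:step}
Let $(\Gamma,u,g)$ be a configuration and let $\eps>0$. In case (S), let $K\ge2$ be arbitrary. There exist a configuration $(\Gamma^+,u^+,g^+)$ and numbers $0<\beta<\eps$ and $0<\ell<s^+<\eps$ such that:
\begin{enumerate}[(i)]
\item $\|g^+-g\|_{C^K}\le\eps$;
\item $h^+=h+\beta\ell\cos(y/\ell)$, where $y$ is the arclength of $\Gamma$, and $\omega(\ell/\eps)+\ell\|h''\|_\infty\le\eps\beta$;
\item $u^+=u$ where $\dist(X,\Gamma)\ge s^+$. Elsewhere, with $R=\dist(X,\Gamma^+)$,
\[
R|\nabla n^+|\le2\sqrt d,\qquad R|\nabla(z^+,c^+,\xi^+)|+|n^+-\nu_{\Gamma^+}|\le\eps .
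\]
\end{enumerate}
\end{proposition}

\section{First construction: the oscillating field}\label{sec:carrier}

\paragraph{Notation and order of the constants.} Fix the data of Proposition \ref{prop:step}. We may assume $\delta\le\lambda$. After reducing $s_0$, we may also assume $|v'|\le\delta/(10K+20)$ for $z\ge z(t_0)$. We then choose, in this order:
\begin{itemize}
\item a length $L$ with $z_\infty+6L<1$. We put $z_i=z_\infty+iL$ and
\[
\chi_*(z)=1-\chi\big(\tfrac{z-z_0}L\big),\qquad c_*(z)=\chi\big(\tfrac{z-z_1}L\big)\Big(1-\chi\big(\tfrac{z-z_4}L\big)\Big);
\]
\item a smooth function $\bar v\ge0$, positive exactly on $(z_3,z_6)$ and small in $C^{K+2}$;
\item a small amplitude $a>0$;
\item a large time $t_1$.
\end{itemize}
In this section and the next, \emph{all implied constants are independent of $t_1$.}

\paragraph{The new clock.} Let $0\le\zeta\le1$ be smooth, positive exactly on $(z(t_1+2),z_4)$, and equal to $1$ on $[z(t_1+3),z_3+L/2]$. Choose $\eta=\eta(t_1)>0$ so small that $\eta t_1\to0$ and $\eta\zeta\to0$ in $C^\infty$ as $t_1\to\infty$. The new clock has speed
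\[
v^+=v+\eta\zeta+\bar v,
\]
and it agrees with the old one for $t\le t_1+2$. Its speed satisfies the hypothesis of Lemma \ref{lem:near}. From now on $t$ and $\cL$ refer to the new clock. Let $t_*$ be the time at which it reaches $z_4$, and set
\[
r=e^{-t_*},\qquad \rho=s/r .
\]
For large $t_1$ we have $t_*\le4L/\eta$, and the clock spends the time $L/\eta$ in $[z_2,z_3]$. Hence
\begin{equation}\label{eq:hold}
c_*(z(t))=1\quad\text{for } \tfrac34t_*\le t\le t_* .
\end{equation}
For $\rho\le1$ the clock is a function $\bar z(\rho)$ which does not depend on $t_1$.

\paragraph{The profile.} Let $\bar\mu(\rho)=\mu(c_*(\bar z(\rho)))$ for $\rho\le1$, and $\bar\mu=\mu_0$ for $\rho\ge1$. This function is smooth and vanishes near $\rho=0$. We define a positive radial function $\psi$ on $\R^d$ and a number $\kappa>0$.

In case (S), $\mu_0>(d-2)^2/4$. So $-\Delta-\bar\mu/\rho^2$ has a negative lowest eigenvalue $-\kappa^2$, and we let $\psi$ be its positive eigenfunction. For $\rho\ge1$ it is $\rho^{1-d/2}$ times a Macdonald function of $\kappa\rho$. Thus $\psi$ decays exponentially, and $(\rho\partial_\rho)^i\log\psi=O(1+\rho)$ for $i\ge1$.

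In case (M), let $\psi$ solve $\Delta\psi+\bar\mu\psi/\rho^2=0$ and be constant near $0$. The function $p=-\rho\psi'/\psi$ solves
\[
\rho p'=p^2-(d-2)p+\bar\mu .
\]
Hence $0\le p\le\Lambda$, and $\Lambda-p=O(\rho^{-1})$ as $\rho\to\infty$. Thus $0<\psi\le C\rho^{-\Lambda}$, and $(\rho\partial_\rho)^i\log\psi=O(1)$ for $i\ge1$. Here we set $\kappa=r^{2\lambda}$.

In both cases we normalize $\max\psi=a$ and put $\ell=r/\kappa$. With $J^0$ the function $J$ of $\Gamma$, and $\rho=|x|$, define
\begin{equation}\label{eq:U}
\bar U(x,y,\theta)=\Big(\frac x{|x|},\ \bar z(\rho),\ c_*(\bar z(\rho)),\ \sqrt{J^0(rx,y)}\,\psi(\rho)e^{i\theta}\Big),\qquad \rho\le1 .
\end{equation}

\begin{proposition}[The oscillating field]\label{prop:carrier}
If $\bar v$ and then $a$ are small enough, and $t_1$ is large, there exist $u^1$ and $g^1$ with $\tau_{g^1}(u^1)=0$ on $\Omega\setminus\Gamma$ and the following properties.
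\begin{enumerate}[(a)]
\item $\|g^1-g\|_{C^K}\le\eps/2$, and $u^1=u$ for $s\ge e^{-t_1}$. For $s<e^{-t_1}$ we have $n=\nu$ and $s|\nabla(z,c,\xi)|\le\eps/4$.
\item $u^1=(X,\bar U(x/r,y,y/\ell))$ for $\rho<1$.
\item For $X$ in $\{\rho<1\}$ and $z\ge z_4$, we have $g^1=|dX|^2+H_0^++\hat g$. Here $H_0^+$ is a tensor on $\Omega$ whose stress is divergence free in $\{\rho<1\}$, and
\[
\hat g=g_*-|dX|^2+\big(P^+(z)+F_1(z)(c-c_*(z))\big)\sigma+H_1^+ .
\]
The function $P^+$ is bounded. On this range $F_1$ and $(P^+)'$ do not depend on $t_1$, and for $z\ge z_5$ they equal $0$ and $\cL z$. The tensor $H_1^+\in\cO(e^{-\delta t/2})$ vanishes for $z\ge z_6$ and is invariant under rotations of $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1{The linear equation} Let $\xi_*=\sqrt J\,\psi(\rho)e^{iy/\ell}$, and work in the region $t\ge(1-\lambda)t_*-1$. Since $\dv(J\psi^2\nabla y)=0$, the quotient $\Delta\xi_*/\xi_*$ is real. By \eqref{eq:hold}, $\mu(c_*(z(t)))=\bar\mu(\rho)$ in this region. Therefore
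\begin{equation}\label{eq:xi}
s^2\Delta\xi_*+(\mu(c_*)+q)\xi_*=0,
\end{equation}
where
\[
q=-\bar\mu-\frac{\cL\psi}\psi+\frac{\kappa^2\rho^2}{J^2}-s^2\Big(2\nabla\log J\cdot\nabla\log\psi+\frac{\Delta\sqrt J}{\sqrt J}\Big).
\]
In our region $\rho\le er^{-\lambda}$ and $s\le er^{1-\lambda}$. In case (S) the first three terms add up to $\kappa^2\rho^2(J^{-2}-1)$. So $q$ and its derivatives are $O(s(1+\rho)^2)=O(s^{1/2})$. In case (M) the first two terms cancel, and $\kappa\rho=sr^{2\lambda-1}\le Cs^\lambda$. In both cases $q\in\cO(s^\lambda)$.

We multiply $q$ by $\chi(t-(1-\lambda)t_*+1)$. We then regard it as a function on $\cU$, through $t=t(z)$, $\nu=n$, $y=y(X)$.

\step2{The map and the metric} In the tube let $u^1=(X,\nu,z(t),c_*(z),\xi^1)$, where
\[
\xi^1=\chi_*(z)\big[\xi_0+(1-\chi(t-t_1-1))(\xi-\xi_0)\big]+\chi(t-(1-\lambda)t_*)\,\xi_* .
\]
Outside the tube let $u^1=u$. Thus the old field is erased on $[z_0,z_1]$, the potential is switched on in $[z_1,z_2]$, and the new field appears afterwards. Define functions of $z$ by
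\begin{gather*}
F_1=\cL c_*+\tfrac12\mu'(c_*)\psi^2\,\mathbf 1_{\{z>z_4\}},\qquad F_2=\cL\chi_*,\\
(P^+)'=\cL z+F_1c_*'+F_2\chi_*'|\xi_0|^2,\qquad P^+=P\ \text{ for } z\le z(t_1).
\end{gather*}
The function $F_1$ is smooth because $\mu'$ vanishes near $c=0$ and $c=1$. With $\xi_0=\xi_0(y(X))$, put
\[
\Phi=P^++F_1(c-c_*)+F_2\operatorname{Re}\big(\overline{\xi_0}(\xi-\chi_*\xi_0)\big)-\tfrac12q|\xi|^2 .
\]
Let $g'$ be obtained from $g$ by adding $(\Phi-P)\sigma-\chi(t-t_1)H_1$, multiplied by a fixed cutoff in $X$ as in Lemma \ref{lem:near}.

The tensors $q|\xi|^2\sigma$ and $\chi(t-t_1)H_1$ tend to zero in $C^K$ as $t_1\to\infty$, by Lemma \ref{lem:flat}. The function $F_2$ tends to zero with $\eta$. The terms $\cL c_*$ and the change in $\cL z$ are small when $\bar v$ and $\eta$ are small. The term containing $\psi^2$ is then small when $a$ is small. Hence $\|g'-g\|_{C^K}\le\eps/4$. The same choices give the gradient bound in (a).

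\step3{The error} The field $E=\tau_{g'}(u^1)$ vanishes for $t<t_1$. For $t\ge t_1$, the tensor $H_0$ does not contribute to it, and what is left of $H_1$ contributes $s^{-2}\cO(s^\delta)$. The rest of the metric is $g_\flat+\Phi_*\sigma$, with $\Phi_*=\Phi-\frac12\mu(c)|\xi|^2$. Since $\tr(\nu^*\sigma)=2/s^2$, its contribution to $s^2E$ has the components
\begin{gather*}
s^2\Delta w-\partial_w\Phi_*\quad(w=z,c,\xi),\qquad -\partial_X\Phi_*,\\
\Big[s^2\dv\big((1+\tfrac{2}{d-1}\Phi_*)\nabla\nu\big)\Big]^\top-\partial_n\Phi_* .
\end{gather*}
Along $u^1$, both $|\xi|^2$ and $\Phi_*$ are functions of $t$ up to $\cO(s^\lambda)$. So the $n$-component is in $\cO(s^\lambda)$. The same holds for the $X$-component, because $\operatorname{Re}(\overline{\xi_0}\,\xi_0')=0$. It holds for the $t$- and $c$-components by the definitions of $P^+$ and $F_1$. For $t<(1-\lambda)t_*$ it holds for the $\xi$-component by the definition of $F_2$.

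For $t\ge(1-\lambda)t_*+1$ the $\xi$-component vanishes, by \eqref{eq:xi}. Call $E^\sharp$ the $\xi$-component of $E$ in the remaining shell $0\le t-(1-\lambda)t_*\le1$.

\step4{The correction} Lemma \ref{lem:near} removes $E-E^\sharp$, with $\hat\xi$ equal to the first summand of $\xi^1$. In the shell, derivatives of order $i$ of $u^1$ are $O(r^{-i})$. Those of $E^\sharp$ are $O(r^{\lambda\Lambda-i-2})$ in case (M), and smaller than every power of $r$ in case (S). Since $\lambda\Lambda=2K+6$, Lemma \ref{lem:away} removes $E^\sharp$ by a tensor of norm $O(r)$.

Let $g^1$ be $g'$ plus these corrections. Then (a) and (b) hold for large $t_1$. In (c), $H_1^+$ is the sum of $-\frac12q|\xi|^2\sigma$ and the tensor $H_1$ of Lemma \ref{lem:near}.
\end{proof}

\section{Second construction: bending the curve}\label{sec:bend}

\begin{proposition}[Bending]\label{prop:bend}
There are $b_1>0$ and $C$, independent of $t_1$, with the following property. For $0<b\le b_1$ and large $t_1$ there is a configuration $(\Gamma^+,u^+,g^+)$ with
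\[
h^+=h+br\cos(y/\ell),\qquad \|g^+-g^1\|_{C^K}\le Cb(1+\kappa^{-2}).
\]
The map $u^+$ equals $u^1$ for $\rho\ge\frac12$, and is given by \eqref{eq:tildeu} with $\phi=0$ for $\rho<\frac12$.
\end{proposition}

\paragraph{Summary of the proof.} The correction must depend smoothly on the slow variable $y$ and on the phase $\theta$ separately, because the target reads them from different coordinates. We therefore treat all phase shifts at once, on a manifold with one extra dimension. There we solve for a correction with compact support in each slice. The obstructions are finitely many moments, and they vanish because the error is the divergence of a difference of two stress tensors.

\begin{proof}
Put $\delta'=\delta/2$. By Proposition \ref{prop:carrier}(c), the tensor $|dX|^2+H_0^+$ contributes nothing to the tension in $\{\rho<1\}$. So we may work with $\hat g$.

\step1{A family of maps} For $\phi\in\R/2\pi\mathbb Z$, let $u_\phi$ be obtained from $u^1$ by multiplying $\xi$ by $e^{i\phi}$. Then $\tau_{\hat g}(u_\phi)=0$ in the punctured tube $\{0<\rho<1\}$. Let $\cM$ be the set of pairs $(X,\phi)$ with $X$ in the tube, and let $\iota_\phi(X)=(X,\phi)$. We call the images of the maps $\iota_\phi$ \emph{leaves}. Consider the curves
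\[
\Gamma_\phi(y)=\Gamma(y)+br\cos(y/\ell+\phi)\,e_1 .
\]
We use two charts $(x,y,\theta)$ on $\cM$. In the \emph{old} chart, $(rx,y)$ are the Fermi coordinates of $X$ with respect to $\Gamma$. In the \emph{new} chart they are the Fermi coordinates with respect to $\Gamma_\phi$. In both, $\theta=y/\ell+\phi$.

The tangent vector of $\Gamma_\phi$ is $\Gamma'(y)-b\kappa\sin\theta\,e_1$. So the point with new coordinates $(x,y,\theta)$ is $\Gamma(y)$ plus $r$ times a smooth function of $(x,y,\theta,b)$. By Taylor's formula, its old coordinates are
\[
(x+A_1,\ y+rA_2,\ \theta+\kappa A_2).
\]
Here $A_1,A_2$ are smooth in $(x,y,\theta,b)$, have bounded derivatives, and vanish at $b=0$.

From now on we work in the new chart, on $\{\rho=|x|<\frac34\}$. The symbol $\cO$ refers to the variables $(\log\rho,\nu,y,\theta,b)$. The leaves carry the metric $r^2(|dx|^2+J^2d(y/r)^2)$, where $J=1+\cO(b+r)$ is affine in $x_1$. The derivative with respect to $y/r$ along a leaf is
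\[
D=r\partial_y+\kappa\partial_\theta .
\]
With $\chi_1=\chi(8\rho-1)$, define
\begin{equation}\label{eq:tildeu}
\tilde U=\big(X,\ \bar U(x+\chi_1A_1,\ y+r\chi_1A_2,\ \theta+\kappa\chi_1A_2)\big),\qquad \tilde u_\phi=\tilde U\circ\iota_\phi .
\end{equation}
Then $\tilde u_\phi=u_\phi$ for $\rho\ge\frac14$, and $\tilde u_\phi$ is singular exactly on $\Gamma_\phi$.

Let $E=\tau_{\hat g}(\tilde u_\phi)$. Near $\rho=0$ we have $c=0$, $n=\nu$ and $(P^+)'=\cL z$, and $\xi$ is smooth in $x$. The tensor $H_1^+$ contributes $\cO(\rho^{\delta'})$ to $r^2\rho^2E$, and the other terms contribute $\cO(\rho)$. Since $E=0$ for $b=0$,
\begin{equation}\label{eq:Ebend}
r^2\rho^2E\in b\,\cO(\rho^{\delta'}),\qquad E=0\ \text{ for }\rho\ge\tfrac14 .
\end{equation}

\step2{The equation on $\cM$} For a symmetric tensor $\gamma$ on $\cM$, let $B(\gamma)=r^2\tau_\gamma(\iota_\phi)$. This defines a linear first order differential operator with smooth coefficients. Let $T$ be the stress of the restriction of $\gamma$ to the leaves, for the metric rescaled by $r^{-2}$. By (T3), $B(\gamma)(D)$ and $B(\gamma)(\partial_i)$ are given by \eqref{eq:divy} and \eqref{eq:divx}, with $D$ in place of $\partial_y$. For the remaining direction, \eqref{eq:tension} gives
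\begin{equation}\label{eq:fifth}
J\,B(\gamma)(\partial_y)=\partial_i\big(J\gamma(\partial_i,\partial_y)\big)+D\big(J^{-1}\gamma(D,\partial_y)\big)+\frac{\partial_y(J\tr T)}{d-1}-T_{00}\,\partial_yJ .
\end{equation}
Let $F=r^2\tilde U^*E$. Our aim in Steps 3 and 4 is to solve
\begin{equation}\label{eq:goal}
B(\gamma')=F,\qquad \gamma'=0\ \text{ for }\rho\ge\tfrac12,\qquad \gamma'\in b(1+\kappa^{-2})\,\cO(\rho^{\delta'}),
\end{equation}
where the components of $\gamma'$ are taken in the basis $d\log\rho,d\nu,dy,d\theta$.

Let $\tilde\gamma=\tilde U^*\hat g$, and let $\gamma^0$ be the pull-back of $\hat g$ by $(X,\phi)\mapsto u_\phi(X)$. Each of these tensors is bounded by the inverse square of the distance to its own singular curve, hence integrable. Away from that curve, $B(\tilde\gamma)=F$ and $B(\gamma^0)=0$ by (T1).

These identities also hold in the sense of distributions. To see this, use the new chart for $\tilde\gamma$ and the old one for $\gamma^0$. The flux of the stress through $\{\rho=\text{const}\}$ tends to zero as in Lemma \ref{lem:stat}. The flux of the first term in \eqref{eq:fifth} is $O(\rho^{d-2})$. Thus
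\begin{equation}\label{eq:diff}
B(\gamma^\Delta)=F,\qquad\text{where }\gamma^\Delta=\tilde\gamma-\gamma^0\text{ is supported in }\{\rho\le\tfrac14\}.
\end{equation}

Below, integrals are taken in $x$, for fixed $(y,\theta)$. \emph{The integral of a component of $\gamma^\Delta$ against a smooth function with bounded derivatives is in $b\,\cO(1)$.} Indeed, the old curve meets the slice at a point that depends smoothly on $(y,\theta,b)$. Translate this point to the origin in the contribution of $\gamma^0$. Then all derivatives of the integrand in $(y,\theta,b)$ are bounded by $C|x|^{-2}$. Finally, $\gamma^\Delta=0$ for $b=0$.

\step3{The directions along the leaves} Let $W$ be the stress of $\gamma^\Delta$ on the leaves. We construct a tensor $T'$ with $\dv T'=F$ on the leaves, and write $Q=W-T'$.

Fix two $O(d-1)$-invariant bump functions, supported in $\{\frac14<\rho<\frac12\}$ and dual to $1$ and $x_1$. Let $T'_{00}$ be the combination of them for which
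\begin{equation}\label{eq:mom}
\int Q_{00}=\int x_1Q_{00}=0 .
\end{equation}
Its coefficients are in $b\,\cO(1)$. Next, use Lemma \ref{lem:slice}(i) to solve
\[
\partial_i(J^2T'_{i0})=JF(D)-J\,DT'_{00} .
\]
By \eqref{eq:diff}, the right hand side equals $\partial_i(J^2W_{i0})+J\,DQ_{00}$. Its integral vanishes by \eqref{eq:mom}, since $J$ is affine in $x_1$. So $T'_{i0}\in b\,\cO(\rho^{\delta'-1})$ is supported in $\{\rho\le\frac12\}$.

We now have $\partial_i(J^2Q_{i0})=-J\,DQ_{00}$. Test this equation with $x_1/J$. Since $J^2\nabla(x_1/J)=J|_{x=0}\,e_1$, it follows from \eqref{eq:mom} that
\begin{equation}\label{eq:mom2}
\int Q_{10}=0 .
\end{equation}

It remains to solve $\partial_j(JT'_{ij})=f_i$, where
\[
f_i=JF(\partial_i)-DT'_{i0}+T'_{00}\partial_iJ=\partial_j(JW_{ij})+DQ_{i0}-Q_{00}\partial_iJ .
\]
The first expression shows that $f\in b\,\cO(\rho^{\delta'-3})$. The second, with \eqref{eq:mom} and \eqref{eq:mom2}, shows that $\int f_1=0$. By $O(d-1)$-invariance, the only other conformal Killing fields that can pair nontrivially with $f$ are $x$ and $2x_1x-|x|^2e_1$. Their divergences are $d$ and $2dx_1$. Hence there is a combination $p$ of the two bump functions, with coefficients in $b\,\cO(1)$, such that $f-\nabla p$ is orthogonal to all conformal Killing fields. Let $S$ solve $\dv S=f-\nabla p$ as in Lemma \ref{lem:slice}(ii), and put $JT'_{ij}=p\delta_{ij}+S_{ij}$.

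The tensor $T'$ is supported in $\{\rho\le\frac12\}$. For $\rho\le\frac14$ it is trace free and $T'_{00}=0$. Write the tensor with stress $T'$ in terms of $dx$ and $d(y/r)$. Replace $d(y/r)$ by $d\theta/\kappa$, which is the same form on the leaves. We obtain a tensor $\gamma'_1$ on $\cM$ with $\gamma_1'(\partial_y,\cdot)=0$. It satisfies the support and size conditions in \eqref{eq:goal}.

\step4{The transversal direction} The form $F-B(\gamma'_1)$ vanishes on the leaves. It is therefore equal to $G\varpi$, where
\[
\varpi=dy-\ell\,d\theta,\qquad G=B(\gamma^\Delta-\gamma'_1)(\partial_y)\in b\,\cO(\rho^{\delta'-2}).
\]
We compute the integral of $JG$. The tensor $Q$ is divergence free. Testing \eqref{eq:divx} for $Q$ with $x_i$ and using \eqref{eq:mom}, we get $\int J\tr Q=D\int x_iQ_{i0}$. Also $\int Q_{00}\,\partial_yJ=0$ by \eqref{eq:mom}. So \eqref{eq:fifth} gives
\[
\int JG=D\Theta,\qquad \Theta=\int J^{-1}\gamma^\Delta(D,\partial_y)+\frac1{d-1}\,\partial_y\!\int x_iQ_{i0}\ \in\ b\,\cO(1).
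\]
Let $\Xi=\Xi_i\,dx_i+\Xi_0\,d\theta/\kappa$, and let $\gamma'_2=\varpi\otimes\Xi+\Xi\otimes\varpi$. The form $\varpi$ has constant coefficients and vanishes on the leaves. Hence \eqref{eq:tension} gives
\[
J\,B(\gamma'_2)=\big(\partial_i(J\Xi_i)+D(J^{-1}\Xi_0)\big)\varpi .
\]
Take for $J^{-1}\Xi_0$ the product of $\Theta$ and the bump function of integral one. Then $JG-D(J^{-1}\Xi_0)$ has zero integral. Lemma \ref{lem:slice}(i) provides $\Xi_i\in b\,\cO(\rho^{\delta'-1})$, supported in $\{\rho\le\frac12\}$, with $B(\gamma'_2)=G\varpi$. The tensor $\gamma'=\gamma'_1+\gamma'_2$ satisfies \eqref{eq:goal}.

\step5{Transfer to the target} Let $\pi_0(Y)=(\rho(z)n,\ y(X),\ \arg\xi)$. Here $\rho(z)$ is the inverse of $\bar z$, and $y(X)$ is the Fermi coordinate of $\Gamma$. By \eqref{eq:tildeu},
\[
\pi_0\circ\tilde U=(x+\chi_1A_1,\ y+rA_2,\ \theta+\kappa\chi_1A_2).
\]
In the variables $(\log\rho,\nu,y,\theta)$ this is the identity plus $b\,\cO(1)$. So $\pi=(\pi_0\circ\tilde U)^{-1}\circ\pi_0$ is a left inverse of $\tilde U$. Its derivatives in $(t,X,n,\xi)$ are bounded wherever $|\xi|$ is bounded below. Along $\tilde U$ we have $|\xi|\ge\frac12\min_{\rho\le1}\psi$, which is positive and independent of $t_1$.

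Apply Lemma \ref{lem:normal} with $\gamma=-\gamma'$, noting that $r^2\rho^2e=2+b\,\cO(1)$. Multiply the resulting tensor by fixed cutoffs in $|\xi|$ and in $X$ which equal $1$ near the image of $\tilde U$, and call the product $H$. By \eqref{eq:Ebend} and \eqref{eq:goal},
\[
H\in b(1+\kappa^{-2})\,\cO(e^{-\delta'(t-t_*)}).
\]
Lemma \ref{lem:flat}, applied to the fixed clock $\bar z$, shows that $H$ is smooth and that $\|H\|_{C^K}\le Cb(1+\kappa^{-2})$. If the cutoff in $X$ is supported in $\{s<s_0\}$, then $H$ vanishes near the part of the image of $u^1$ where $\rho\ge\frac34$, because there $z\le\bar z(\frac34)$.

Let $\Gamma^+=\Gamma_0$ and $g^+=g^1+H$. Let $u^+$ be $\tilde u_0$, extended by $u^1$. Then $\tau_{g^+}(u^+)=0$ on $\Omega\setminus\Gamma^+$. In a small tube around $\Gamma^+$, Definition \ref{def:conf} holds with the new clock, with $\xi_0=\psi(0)e^{iy/\ell}$ reparametrized by arclength, and with $H_1^++H$ in place of $H_1$.
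\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Take $b=b_0\min\{1,\kappa^2\}$, where $b_0$ is small and independent of $t_1$. Put $\beta=b\kappa$ and $s^+=e^{-t_1}$, so that $br=\beta\ell$. Then (i) follows from Propositions \ref{prop:carrier} and \ref{prop:bend}.

Let $t_1\to\infty$. In case (S), $\beta$ is constant and $\ell\to0$. In case (M), $\beta=b_0r^{6\lambda}$, while
\[
\ell\le\ell^\alpha=r^{10\lambda(1-2\lambda)}\le r^{8\lambda}.
\]
So (ii) holds for large $t_1$, and $\ell<s^+$.

Finally, (iii) follows from Proposition \ref{prop:carrier}(a) and \eqref{eq:tildeu}. Indeed, for $\rho\ge\frac18$ the distances and directions from the two curves differ by relative errors $O(b)$. For $\rho\le\frac18$ the component $n^+$ is the Fermi direction of $\Gamma^+$, and $r$ times the curvature of $\Gamma^+$ is $O(b+r)$.
\end{proof}

\section{Proof of the main theorems}

\subsection{The limit map}

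Start from the straight line $\Gamma_0$, a clock with $t_0=0$, $z(0)=0$ and very small $v$, and
\[
u_0=(X,\nu,z(t),0,0),\qquad g_0=g_*+P(z)\sigma,\qquad P'=\cL z,\quad P(0)=0 .
\]
This is a configuration. Apply Proposition \ref{prop:step} repeatedly, with $K=j+1$ at the $j$-th step in case (S), and with the given $K$ in case (M). We obtain $(\Gamma_j,u_j,g_j)$ and numbers $\beta_j,\ell_j,s_j$. We take the tolerances with $\eps_1$ very small and $\eps_{j+1}\le\beta_j\ell_j/100$.

Then $g_j\to g$ in $C^\infty$ in case (S), and in $C^K$ in case (M). The limit $g$ is as close as we wish to $g_*$ in $C^2$. Also $h_j\to h$ in $C^1$, with
\begin{equation}\label{eq:tail}
\|h-h_j\|_\infty\le2\eps_{j+1}s_{j+1}\le\beta_j\ell_j/50 .
\end{equation}
Let $\Gamma$ be the graph of $h$, and let $R=\dist(\cdot,\Gamma)$. The tubes $\{\dist(\cdot,\Gamma_{j-1})<s_j\}$ are nested neighborhoods of $\Gamma$ which shrink to $\Gamma$. So $u_j$ is eventually constant in $j$ near each point outside $\Gamma$, and this defines a smooth map $u$ on $\Omega\setminus\Gamma$.

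Between the $j$-th tube and the next we have $u=u_j$ and $\dist(\cdot,\Gamma_j)\ge s_{j+1}$. Hence \eqref{eq:tail} and Proposition \ref{prop:step}(iii) give
\begin{equation}\label{eq:grad}
|\nabla u|^2\le\frac{C_0d}{R^2},\qquad R|\nabla(z,c,\xi)|+|n-\nu_\Gamma|\to0\quad\text{as }R\to0,
\end{equation}
with an absolute constant $C_0$. The first bound also holds for each $u_j$, with $\Gamma_j$ in place of $\Gamma$. So $|\nabla u_j|$ is bounded in $L^{5/2}_{loc}$, and $u_j\to u$ strongly in $W^{1,2}_{loc}$. By Lemma \ref{lem:stat}, $u$ is weakly harmonic and stationary for $g$.

By \eqref{eq:grad}, every blow-up at a point of $\Gamma$ has constant components $X,z,c,\xi$. Its $n$-component is the direction from the tangent line of $\Gamma$. Thus $\cS(u)=\cS^1(u)=\Gamma$.

Restrict $u$ to the ball $B_{1/2}$. Let $\mathbb T^{d+5}$ be a product of circles of radius $10$. Then $(\cU\cap\{|X_{d+1}|<1\},g_\flat)$ is isometric to an open subset of $\cN$. Cutting off $g-g_\flat$ outside a neighborhood of the image gives a metric on $\cN$. For $k>1$, extend $u$ to be constant in $k-1$ further variables. After rescaling the ball, properties (i) and (ii) of Theorem \ref{thm:A} are proved.

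\subsection{Failure of higher order rectifiability}

Suppose that a $k$-dimensional $C^{1,\omega}$ submanifold $M$ meets $\Gamma\times\R^{k-1}$ in a set of positive measure. At a density point of the intersection the two tangent planes agree. Near that point $M$ is therefore a graph over the last $k$ variables. By Fubini's theorem, $h$ agrees on a set $A\subset\R$ of positive measure with a function $f$ satisfying
\[
|f'(a)-f'(a')|\le C\omega(C|a-a'|).
\]

Let $a_0$ be a density point of $A$. Let $y_j$ be the arclength of $\Gamma_{j-1}$ as a function of $X_{d+1}$, so that $1\le y_j'\le1.005$. The points $a\in[a_0,a_0+7\ell_j]$ with $\cos(y_j(a)/\ell_j)\ge\frac12$ form a set of measure at least $\ell_j$. So for large $j$ one of them satisfies $a,\,a\pm\pi\ell_j\in A$.

Take second differences at $a$ with step $\pi\ell_j$. The second difference of $\cos(y_j/\ell_j)$ is at most $-1.9$. By Proposition \ref{prop:step}(ii) and \eqref{eq:tail},
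\[
|h(a+\pi\ell_j)-2h(a)+h(a-\pi\ell_j)|\ge1.9\,\beta_j\ell_j-\pi^2\ell_j^2\|h_{j-1}''\|_\infty-4\|h-h_j\|_\infty\ge\beta_j\ell_j .
\]
The left hand side is also the second difference of $f$. For large $j$ it is therefore at most
\[
C\ell_j\,\omega(C\ell_j)\le C\ell_j\,\omega(\ell_j/\eps_j)\le C\eps_j\beta_j\ell_j .
\]
This is a contradiction. Property (iii) follows in both cases, and Theorem \ref{thm:A} is proved. \qed

\subsection{Minimality}

To prove Theorem \ref{thm:B}, it remains to show that in case (M), for large $d$, the map $u$ is the unique minimizer. By Fubini's theorem it is enough to treat $k=1$. Below, $C$ denotes absolute constants.

Embed $\cN$ in a Euclidean space as a product of round spheres of radius at least one. On the sphere factor, $g_*-g_\flat$ is multiplication by $-\mu(c)|\xi|^2/(d-1)$, and $\mu_0\le\Lambda d$. We cut this function off at scale $1/d$ in $\xi$ and at scale $1$ in $c$. The remainder $g-g_*$ is as small as we wish in $C^2$. Hence the metric is the restriction of a field $\mathsf G$ of symmetric matrices on the ambient space with
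\[
\mathsf G\ge\tfrac12I,\qquad |\mathsf G|+|D\mathsf G|\le C,\qquad |D^2\mathsf G|\le C\Lambda
\]
in operator norms.

Let $\bar u$ be a map into $\cN$ with the same trace as $u$, and put $w=\bar u-u$. By Taylor's formula,
\[
\mathsf G(\bar u)(\nabla\bar u,\nabla\bar u)-\mathsf G(u)(\nabla u,\nabla u)\ge\tfrac12|\nabla w|^2+I(w)-C|w||\nabla u||\nabla w|-C\Lambda|w|^2|\nabla u|^2,
\]
where $I(V)=2\mathsf G(u)(\nabla u,\nabla V)+(D_V\mathsf G)(u)(\nabla u,\nabla u)$.

Since $u$ is weakly harmonic, $\int I(w)=\int I(w^\perp)$, where $w^\perp$ is the part of $w$ normal to $\cN$ at $u$. On the $i$-th factor, of radius $R_i\ge1$, we have $w_i^\perp=-|w_i|^2u_i/(2R_i^2)$. Hence
\[
|w^\perp|\le|w|^2,\qquad |\nabla w^\perp|\le|w||\nabla w|+|w|^2|\nabla u| .
\]
By Young's inequality, the difference of the energies of $\bar u$ and $u$ is therefore at least
\[
\tfrac14\int|\nabla w|^2-C\Lambda\int|\nabla u|^2|w|^2 .
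\]
Hardy's inequality on the slices $\{X_{d+1}=\text{const}\}$, centered on $\Gamma$, gives
\[
\int\frac{|w|^2}{R^2}\le\frac C{(d-2)^2}\int|\nabla w|^2 .
\]
Together with \eqref{eq:grad}, this bounds the difference of the energies from below by
\[
\Big(\frac14-\frac{C\Lambda}d\Big)\int|\nabla w|^2 .
\]
The number $\Lambda=10(2K+6)/\alpha$ does not depend on $d$. So this quantity is positive for $d\ge d_0(K,\alpha)$, unless $\bar u=u$. Theorem \ref{thm:B} is proved. \qed

\end{document}
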